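\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Db}{\overline{D}}

\begin{document}

\title[Congruences with multiples of a subvariety]{Congruences between a subvariety of an abelian variety and multiples of another subvariety}
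\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Z$ be subvarieties of an abelian variety $A$ over $\Qbar$. When both are curves and $\dim A\geq 3$, Barroero, Dill, and K\"uhne showed that a multiple $nx$ of a point $x\in X$ rarely lies on $Z$. We bound the ideals modulo which $nx$ can lie on $Z$. If $\dim X+\dim Z\leq\dim A-2$, the logarithmic greatest common divisor of $nx$ and $Z$ is at most $\varepsilon\hh(nx)$ for all large $n$ and all algebraic points $x\in X$, of any degree, outside finitely many proper algebraic subgroups. If $\dim X+\dim Z=\dim A-1$, the same holds with an additional term $O(n^2)$, which cannot be omitted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Zilber and Pink predict that a subvariety of an abelian variety meets algebraic subgroups of large codimension only for special reasons. A question of Levin, originally posed for tori \cite[Notes to Chapter 1]{Zan}, singles out the graphs of the multiplication maps. Barroero, Dill, and K\"uhne answered its abelian version. They deduce their main theorem \cite[Theorem 1.2]{BDK} from the following arithmetic statement.

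\begin{theorem}[{\cite[Theorem 6.1]{BDK}}]\label{thm:BDK}
Let $A$ be an abelian variety of dimension $\geq3$ over $\Qbar$. If the irreducible curves $C_1,C_2\subseteq A$ do not lie in a common proper algebraic subgroup, then the points of the form $(x,nx)$, $n\in\ZZ$, are not Zariski dense in $C_1\times C_2$.
\end{theorem}

Over $\Qbar$, one can go on to ask how close $nx$ comes to $C_2$. For a closed subscheme $Z\subseteq A$, closeness at all places together is measured by the height $h_Z(y)$ of a point $y\notin Z$ relative to $Z$. This is Silverman's generalized logarithmic greatest common divisor \cite{Sil05}, whose definition is recalled below. If $y$ is defined over a number field $F$ and lies on $Z$ modulo an ideal $\mathfrak a\subseteq\OO_F$, in a fixed projective model, then
\[
\log \#(\OO_F/\mathfrak a)\leq[F:\QQ]\,(h_Z(y)+O(1)).
\]
The trivial bound is $h_Z(y)=O(1+\hh(y))$, where $\hh$ is a N\'eron--Tate height. Our main result is the following.

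\begin{theorem}\label{thm:main}
Let $A$ be an abelian variety of dimension $g$ over $\Qbar$, let $X\subseteq A$ be a closed subvariety, and let $Z\subseteq A$ be a non-empty closed subscheme with
\[
\dim X+\dim Z<g.
\]
For every $\varepsilon>0$, there are a constant $c$ and a finite union $E$ of proper algebraic subgroups of $A$ such that the following holds for all $x\in(X\setminus E)(\Qbar)$ and all integers $n$ with $|n|\geq c$.
\begin{enumerate}
\item[(i)] We have $nx\notin Z$ and $h_Z(nx)\leq\varepsilon\,\hh(nx)+c\,n^2$.
\item[(ii)] If $\dim X+\dim Z\leq g-2$, then $h_Z(nx)\leq\varepsilon\,\hh(nx)$.
\end{enumerate}
\end{theorem}

Apart from the dimension condition, nothing is assumed about $X$ or $Z$. Neither the height nor the degree of $x$ is restricted, and there is no discriminant term.

Theorem \ref{thm:BDK} already follows from the first assertion in (i). Indeed, if $C_1$ lies in a proper algebraic subgroup $G$, then $nx$ belongs to the finite set $C_2\cap G$. Otherwise, $|n|<c$ or $x$ belongs to the finite set $C_1\cap E$. For curves, the exceptions in (ii) can also be made explicit and independent of $\varepsilon$.

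\begin{corollary}\label{cor:curves}
Suppose that $g\geq4$ and that neither of the irreducible curves $C_1,C_2\subseteq A$ lies in a proper algebraic subgroup. For every $\varepsilon>0$, there is a constant $c$ such that
\[
nx\notin C_2\quad\text{and}\quad h_{C_2}(nx)\leq\varepsilon\,\hh(nx)
\]
whenever $|n|\geq c$ and $x\in C_1(\Qbar)$ lies in no algebraic subgroup of dimension $\leq1$.
\end{corollary}

Both dimension conditions in Theorem \ref{thm:main} are sharp. Let $A=E_0^{d+1}\times A'$ with $E_0$ an elliptic curve and $d\geq1$. Choose an irreducible $X$ of dimension $d$ that lies in no proper algebraic subgroup, dominates the first $d$ factors, and whose image in $E_0^{d+1}$ is not a coset. The points $x\in X$ whose first $d$ coordinates are torsion are Zariski dense. Outside a proper closed subset, they have bounded height and satisfy $\hh(x_{d+1})\gg1$ by the Bogomolov conjecture \cite{Ull,Zha98}. Let $n$ be a large multiple of the orders of these $d$ coordinates. Then $nx$ lies on $\{0\}\times E_0\times A'$, which has dimension $g-d$. For $Z=\{0\}\times A'$, which has dimension $g-d-1$, we get $h_Z(nx)\gg n^2\gg\hh(nx)$. So the term $cn^2$ in (i) is needed, already for two curves in an abelian threefold.

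Earlier work on Levin's question includes \cite{BH,Box,Smi}, and Baldi and Urbanik \cite{BU} consider subvarieties of any dimension. A proof of the Zilber--Pink conjecture for abelian varieties is given in the preprint \cite{OAI}, and proofs for all mixed Shimura varieties have since been announced (see the introduction of \cite{DO}). The assertion $nx\notin Z$ belongs to this circle of results. We prove it along the way, without using them, and do not regard it as new. These results concern exact intersections and give no bound for $h_Z$.

Bounds for greatest common divisors go back to Bugeaud, Corvaja, and Zannier \cite{BCZ}, who treat the powers of a single point of a torus. Campagna and Dill \cite{CD} view such bounds as unlikely intersections over $\ZZ$, which explains the additional dimension in (ii). When $X$ is a single point, (ii) is an estimate of the kind that Silverman \cite{Sil05} derived from Vojta's conjecture. Levin \cite{Lev} has recently proved it for abelian surfaces. We need this case in every dimension and prove it in Section \ref{sec:point}, without claiming priority for that section. The contribution of Theorem \ref{thm:main} is the uniformity over all algebraic points of a variety of positive dimension. Our constants are not effective.

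Here is an outline of the proof. Section \ref{sec:reductions} reduces it to generic sequences. The main case, in which $X$ lies in no proper coset, is treated in Section \ref{sec:transverse}. There we construct an auxiliary function
\[
F(x,y)=\sum_l f_l(x)\,\theta_l(nx-y)
\]
vanishing on $X\times Z$, where the $\theta_l$ have a large fixed degree $M$ and the $f_l$ have degree $\delta n^2$ with $\delta$ small. Siegel's lemma gives $F$ of height
\[
O\bigl(\delta^{-\dim X}M^{\dim X+1-\codim Z}\,n^2\bigr),
\]
and the exponent of $M$ accounts for the difference between (i) and (ii). The product formula at $(x,nx)$ then bounds $h_Z(nx)$. The use of Thue's method uniformly along a curve goes back to Amoroso, Masser, and Zannier \cite{AMZ}.

To control the vanishing of $F$ at $(x,nx)$, we show that $X-W=A$ for every variety $W\ni nx$ of bounded degree and height $O(n^2)$ over a field of bounded degree. This step is prepared in Sections \ref{sec:geometry} to \ref{sec:lower}. It adapts the strategy of \cite{BDK}, which combines the method of Vojta \cite{Voj} and Faltings \cite{Fal} with that of Ullmo \cite{Ull} and Zhang \cite{Zha98}. Varying auxiliary varieties of minimal dimension are used in the same way in \cite{OAI}. Finally, Section \ref{sec:proof} combines the main case with the case of a point.

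\subsection*{Notations}

Varieties and points are defined over $\Qbar\subseteq\CC$ unless stated otherwise. We let $K$ be a totally complex number field over which the fixed data are defined, and enlarge it when necessary. The symbol $\sum_v$ denotes the sum over the places of any number field $F\supseteq K$ over which the summand is defined, with weights $[F_v:\QQ_v]/[F:\QQ]$. The absolute value $|\cdot|_v$ on $\CC_v$ extends a standard one on $\QQ$. Vectors carry the maximum norm, and $h$ is the projective height. We write $\gamma_v$ for non-negative constants that depend only on fixed data and on the place of $K$ below $v$, and that vanish for all but finitely many such places. They may change from line to line.

Each abelian variety is embedded in a projective space by a symmetric, rigidified, very ample line bundle $L$. We write $\Lb$ for $L$ with its canonical metrics \cite{Zha95} and $\hh$ for the associated height. Tensor products are often written additively. If forms $f_j$ of degree $k$ define the subscheme $Z$, we put
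\[
\lambda_{Z,v}(y)=\log^+\frac{|y|_v^k}{\max_j|f_j(y)|_v},\qquad h_Z(y)=\sum_v\lambda_{Z,v}(y).
\]
The following properties hold up to $\gamma_v$ \cite{Sil87}. The function $\lambda_{Z,v}$ is independent of the choices, increasing in $Z$, and compatible with pullback. It turns intersections into minima. It is at most a constant times the sum of the functions attached to the reduced irreducible components of $Z$.

\section{Reductions}\label{sec:reductions}

\subsection{Generic sequences}

We work with families indexed by a set with an ultrafilter, and we suppress the index. Statements are meant to hold for almost all indices. Limits and the symbols $O$, $o$, $\gg$ refer to the ultrafilter. An object is \emph{fixed} if it does not depend on the index, so an object that ranges over a finite set may be regarded as fixed. Abelian varieties are always fixed. A point of a fixed irreducible variety is \emph{generic} if it lies in no fixed proper closed subset.

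\begin{theorem}\label{thm:sequence}
Let $X\subseteq A$ be a fixed irreducible subvariety that lies in no proper algebraic subgroup, and let $Z$ be a fixed non-empty closed subscheme with $\dim X+\dim Z<g$. Let $x\in X$ be generic and let $n\to+\infty$. Then $nx\notin Z$. If moreover $\dim X+\dim Z\leq g-2$ or $\hh(x)\to\infty$, then
\[
h_Z(nx)=o\bigl(n^2(1+\hh(x))\bigr).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} using Theorem \ref{thm:sequence}]
Suppose that Theorem \ref{thm:main} fails for some $\varepsilon$. Enumerate the proper algebraic subgroups of $A$. For each $i\geq1$, choose a counterexample $(x_i,n_i)$ with $c=i$ and with $E$ the union of the first $i$ subgroups. Fix a non-principal ultrafilter. After replacing $(n,Z)$ by $(-n,-Z)$ if necessary, we have $n\to+\infty$.

Replace $X$ by the smallest closed subset containing almost all $x_i$. It is irreducible, it lies in no proper algebraic subgroup, and $x$ is generic in it. As $X\neq A$, it is not a torsion coset, so $\hh(x)\gg1$ by \cite{Zha98}. Theorem \ref{thm:sequence} gives $nx\notin Z$. If the inequality in (i) fails, then $\hh(x)\to\infty$ by the trivial bound. Thus, whichever inequality fails, Theorem \ref{thm:sequence} gives $h_Z(nx)=o(\hh(nx))$, a contradiction.
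\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
By Theorem \ref{thm:main}, only the finitely many $x\in C_1\cap E$ remain. For such an $x$, the Zariski closure $G$ of $\ZZ x$ is a proper subgroup of dimension $\geq2$, and $C_2\cap G$ is finite. Let $r$ be the index of the identity component $G^0$. Write $n=rn'+a$ with $0\leq a<r$, and put $Z_a=(C_2-ax)\cap G^0$. Then $h_{C_2}(nx)=h_{Z_a}(n'rx)+O(1)$. This is bounded if $Z_a$ is empty. Otherwise, apply Theorem \ref{thm:main} in $G^0$ to $Z_a$ and the point $rx$, which lies in no proper algebraic subgroup of $G^0$.
\end{proof}

\subsection{Controlled varieties}

Let $t\geq1$. An irreducible projective variety $W$ is \emph{$t$-controlled} if its degree and the degree of its field of definition are $O(1)$ and the height $h(W)$ of its Chow form is $O(t)$. We use the same term for homogeneous forms. A point $p\in W$ is \emph{$t$-generic} if it lies on no $t$-controlled proper subvariety of $W$. By Northcott's theorem, a generic point of a fixed variety is $1$-generic.

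We use three standard facts. The first comes from Zhang's inequalities \cite{Zha95} and the second from the theory of Chow forms and the arithmetic B\'ezout theorem \cite{BGS}.
\begin{enumerate}
\item[(C1)] For $W\subseteq A$ of bounded degree, the condition $h(W)=O(t)$ is equivalent to $(\Lb|_W)^{\dim W+1}=O(t)$. It is also equivalent to the density of the points of height $O(t)$ in $W$. In particular, fixed homomorphisms preserve $t$-controlled varieties.
\item[(C2)] A $t$-controlled variety is cut out, as a set, by $t$-controlled forms. The components of its intersection with a $t$-controlled hypersurface are $t$-controlled.
\item[(C3)] If $W\subseteq A$ has bounded degree, so has the identity component of its stabilizer. This abelian subvariety therefore ranges over a finite set and may be regarded as fixed.
\end{enumerate}

\section{Geometry}\label{sec:geometry}

\subsection{Stabilizers and degrees}

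The following lemma is well known; compare \cite{Fal} for (i) and \cite{Deb} for (ii). Generic finiteness always refers to the map onto the image.

\begin{lemma}\label{lem:finite}
Let $X,W,Y_0,\dots,Y_g$ be irreducible subvarieties of $A$.
\begin{enumerate}
\item[(i)] If all $Y_j$ have finite stabilizer, then $(u_j)_j\mapsto(u_j-u_{j+1})_j$ is generically finite on $Y_0\times\dots\times Y_g$.
\item[(ii)] If $X-W$ has finite stabilizer, then $(x,y)\mapsto x-y$ is generically finite on $X\times W$.
\end{enumerate}
\end{lemma}

\begin{proof}
View tangent spaces inside $\Lie A$. A vector that is tangent to a subvariety at every smooth point lies in the Lie algebra of its stabilizer. In (i), we can therefore choose smooth points $u_j\in Y_j$ one after another so that $T_{u_0}Y_0\cap\dots\cap T_{u_j}Y_j$ decreases until it is zero. The differential is then injective at $(u_j)_j$.

For (ii), put $Y=X-W$ and suppose that all fibers have positive dimension. For a smooth point $u\in Y(\CC)$, choose an irreducible curve $\Gamma\subseteq X\cap(W+u)$. For each smooth $x\in\Gamma$, the curve $\Gamma-x+u$ lies in $Y$, so $T_x\Gamma\subseteq T_uY$. These lines span the Lie algebra of the abelian subvariety $B_u\neq0$ generated by $\Gamma-\Gamma$. There are only countably many abelian subvarieties, so the same $B_u$ occurs for a Zariski dense set of $u$. It then stabilizes $Y$, a contradiction.
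\end{proof}

Let $W=W_1\times\dots\times W_m\subseteq A^m$ have dimension $e$, let $b_1,\dots,b_m$ be positive integers, and set $V=\prod_jb_j^{2\dim W_j}$. The differential of $\beta=([b_1],\dots,[b_m])$ preserves the tangent spaces of $W$ and multiplies volumes on them by $V$. Hence, if a homomorphism $\psi:A^m\to A^k$ is generically finite on $W$, then
\begin{equation}\label{eq:homogeneity}
(\beta^*\psi^*L^{\boxtimes k})^e\cdot W=V\,\bigl((\psi^*L^{\boxtimes k})^e\cdot W\bigr)\geq V.
\end{equation}

\subsection{A zero estimate}

\begin{lemma}\label{lem:zero}
Let $X,W\subseteq A$ be irreducible with $X-W=A$, and put $\Delta=\deg W$. Let $n,M,a$ be positive integers with $a\Delta^g\deg X<n^2$. If $\sum_lf_l\otimes\theta_l$ is a non-zero element of $H^0(X,aL)\otimes H^0(A,ML)$, then $\sum_lf_l(x)\theta_l(nx-y)$ does not vanish identically on $X\times W$.
\end{lemma}

\begin{proof}
Suppose that it does. For general $u\in A$, the section $F_u=\sum_l\theta_l(u)f_l$ is non-zero on $X$ and vanishes on
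\[
S_u=X\cap[n]^{-1}(W+u).
\]
So $k=\codim W\geq1$. By Kleiman's transversality theorem, this intersection is proper and generically transverse. Since $X$ meets every translate of $W$,
\[
\deg S_u=n^{2k}\,(X\cdot W\cdot L^{\dim X-k})\geq n^{2k}.
\]
On the other hand, $S_u$ is cut out in $X$ by sections of $\Delta n^2L$. Intersect the divisor of $F_u$ with $k-1$ general such sections. The result has the dimension of $S_u$ and contains $S_u$. Therefore $\deg S_u\leq a(\Delta n^2)^{k-1}\deg X<n^{2k}$, a contradiction.
\end{proof}

\subsection{The product theorem}

Consider a power series in $m$ groups of variables. Its \emph{index} with respect to $(d_1,\dots,d_m)$ is the minimum of $\sum_j|\nu_j|/d_j$ over the exponents $(\nu_1,\dots,\nu_m)$ that occur in it. For a section of a line bundle, the index does not depend on the trivialization. Neither does a coefficient at which the minimum is attained, if it is viewed as an element of the fiber. We use Faltings's product theorem \cite{Fal} in the following form, which is contained in \cite[Corollary, pp.~219--220]{Eve}.

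\begin{proposition}\label{prop:product}
Given $m\geq2$, integers $w_1,\dots,w_m\geq0$, and $\eta>0$, there is a constant $C$ with the following property. Let $G\neq0$ be a form of multidegree $(d_1,\dots,d_m)$ on $\prod_j\PP^{w_j}$, defined over a number field $F$, with $d_j/d_{j+1}\geq C$. Suppose that $G$ has index $\geq\eta$ at $q$ with respect to its multidegree. Then some $q_j$ lies on an irreducible $Y\subsetneq\PP^{w_j}$ of degree $\leq C$, defined over an extension of $F$ of degree $\leq C$, with
\[
d_j\,h(Y)\leq C\,(d_1+h(G)).
\]
\end{proposition}

To include a factor $\PP^0$, replace it by a $\PP^1$ on which $G$ is a power of a coordinate. Then apply \cite{Eve} to a component of the index locus that contains this whole line through $q$.

\section{Arithmetic}\label{sec:arithmetic}

\subsection{Distances}

For $\CC_v$-points of a projective space, put
\[
\dist_v(p,q)=\min\Bigl\{1,\frac{\max_{j,k}|p_jq_k-p_kq_j|_v}{|p|_v|q|_v}\Bigr\}.
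\]
The ultrametric inequality holds up to a factor $e^{\gamma_v}$, and fixed morphisms of projective varieties are Lipschitz with constant $e^{\gamma_v}$. Applied to addition, this shows that all translations of $A$ are Lipschitz with constant $e^{\gamma_v}$. For a non-empty closed subset $Z$, put
\[
\dist_v(y,Z)=\inf_{z\in Z(\CC_v)}\dist_v(y,z),\qquad h^\circ_Z(y)=-\sum_v\log\dist_v(y,Z).
\]
A form $f$ of bounded degree $k$ that vanishes on $Z$ satisfies $|f(y)|_v\leq e^{\gamma_v}|f|_v|y|_v^k\dist_v(y,Z)$. So if $Z$ is a union of $O(1)$ varieties that are $t$-controlled and $y\notin Z$, then $\dist_v(y,Z)=1$ for all but finitely many $v$, and the product formula gives
\begin{equation}\label{eq:liouville}
h^\circ_Z(y)=O(t+\hh(y)).
\end{equation}
The next lemma is a \L ojasiewicz inequality in families.

\begin{lemma}\label{lem:distance}
Let $B$ and $A'$ be abelian varieties. Let $Z\subseteq B\times A'$ be a fixed irreducible subvariety that maps onto $A'$, with fibers $Z_t\subseteq B$. Let $Y\subseteq A'$ be the closed set where $\dim Z_t$ exceeds its generic value $e$. Then $\codim Y\geq2$, and there is a constant $C$ such that
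\[
\lambda_{Z,v}(y,t)\leq C\bigl(-\log\dist_v(y,Z_t)+\lambda_{Y,v}(t)\bigr)+\gamma_v
\]
for all $y\in B(\CC_v)$ and $t\in(A'\setminus Y)(\CC_v)$. In particular, $h_Z\leq Ch_Z^\circ+O(1)$ if $A'=0$.
\end{lemma}

\begin{proof}
The bound on the codimension follows from the irreducibility of $Z$. Cover $A'\setminus Y$ by finitely many affine open sets $U=\{f\neq0\}$ for which there are linear forms $\ell=(\ell_0,\dots,\ell_e)$ without common zero on any $Z_t$, $t\in U$. Over $U$, the family of affine cones over the $Z_t$ is finite, of some degree $D$, over the normal variety $\mathbb A^{e+1}\times U$.

Let $\xi$ be a vector of indeterminates. Take the characteristic polynomial of the function $z\mapsto\xi\cdot z$ over the point $(\ell(y),t)$ and evaluate it at $\xi\cdot y$. This gives a polynomial $G(\xi,y,t)$ in $\xi$ and $y$ with coefficients regular on $U$. It is homogeneous of degree $D$ in $y$ and vanishes for $(y,t)\in Z$. For given $y$ and $t$, it factors as
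\[
G(\xi,y,t)=\prod_{k=1}^D\xi\cdot(y-z_k)
\]
with all $z_k$ on the cone over $Z_t$. Normalize $|y|_v=1$. By the lemmas of Gauss and Gelfond,
\[
\dist_v(y,Z_t)^D\leq e^{\gamma_v}|G(\cdot,y,t)|_v.
\]
After multiplication by a power of $f$, the coefficients of $G$ with respect to $\xi$ extend to sections on $B\times A'$ that vanish on $Z$. Hence
\[
\log|G(\cdot,y,t)|_v\leq-\lambda_{Z,v}(y,t)+C\lambda_{\{f=0\},v}(t)+\gamma_v.
\]
Choose the $U$ for which $\lambda_{\{f=0\},v}(t)$ is smallest. The hypersurfaces $\{f=0\}$ intersect in $Y$, so the lemma follows.
\end{proof}

\subsection{Small sections}

We normalize arithmetic intersection numbers by the degree of the ground field. An adelic line bundle is \emph{nef} if it is semipositive and all points have non-negative height. We write $\Nb\leq\Nb'$ if $\Nb'-\Nb$ is nef, and $\OO(c)$ for the trivial bundle with constant metrics and height $c$. We write $\|s\|_v$ for the supremum norm of a section, and call $s$ \emph{small} if $s\neq0$ and $\|s\|_v\leq1$ for all $v$.

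Intersection numbers of nef bundles are non-negative, hence monotone. They remain non-negative if one factor is replaced by a bundle of which a positive multiple has a small section. We use Yuan's bigness theorem \cite[Theorem 2.2]{Yua} in its adelic form \cite[Theorem 5.2.2]{YZ}.

\begin{lemma}\label{lem:yuan}
Let $\Nb_1,\Nb_2$ be nef on an irreducible projective variety of dimension $e$ over a number field. If $\Nb_1^{e+1}>(e+1)\Nb_1^e\Nb_2$, then a positive multiple of $\Nb_1-\Nb_2$ has a small section.
\end{lemma}

We also use the Siegel lemma of Bombieri and Vaaler \cite[Sections 2.8 and 2.9]{BG}.

\begin{lemma}\label{lem:siegel}
Let $0\neq U\subseteq K^r$ be a subspace. Suppose that $U\otimes\Qbar$ is cut out by linear forms over $\Qbar$ of height $\leq\eta$. Then $U$ contains a non-zero vector of height at most
\[
\frac{r-\dim U}{\dim U}\,(\eta+\log r)+O(1),
\]
where the implied constant depends only on $K$.
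\end{lemma}

Now fix $m$, and let $b_1\geq\dots\geq b_m$ be positive integers. On $A^m$, put
\[
\Lb_j=\pr_j^*\Lb,\qquad\Lb_{jk}^\pm=(b_j\pr_j\pm b_k\pr_k)^*\Lb,\qquad\Db=\sum_jb_j^2\Lb_j.
\]
These bundles are nef. The theorem of the cube gives isometries
\begin{align}
\Lb_{jk}^++\Lb_{jk}^-&=2b_j^2\Lb_j+2b_k^2\Lb_k,\label{eq:cube1}\\
\Lb_{jk}^-&=(b_j^2+b_jb_k)\Lb_j+(b_k^2+b_jb_k)\Lb_k-b_jb_k(\pr_j+\pr_k)^*\Lb.\label{eq:cube2}
\end{align}
For a positive integer $T$, a \emph{bundle of size $T$} is an integral combination
\[
\Nb=\sum_j\alpha_j\Lb_j+\sum_{j<k}\beta_{jk}\Lb_{jk}^-,\qquad|\alpha_j|\leq Tb_j^2,\quad0\leq\beta_{jk}\leq T.
\]

Let $H\geq b_1^2$, let $W_j\subseteq A$ be $(H/b_j^2)$-controlled, and define $W$, $e$, $V$ as in \eqref{eq:homogeneity}. The height of a product is a linear combination of the heights of its factors, each multiplied by the degrees of the others. Hence, by (C1), we have on $W$
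\begin{equation}\label{eq:numbers}
D^e=O(V),\qquad(\Db+\OO(H))^{e+1}=O(HV).
\end{equation}

\subsection{Schwarz estimates}

\begin{lemma}\label{lem:frame}
Let $\eta>0$. There are numbers $r_v\in(0,1]$ and $\eta_v\geq0$, indexed by the places of $K$ and equal to $1$ and $0$ for all but finitely many of them, with $\sum_v\eta_v\leq\eta$ and the following property. For any weights $b_j$, any $\Nb$ of size $T$, and any $p\in A^m(\CC_v)$, there is a trivializing section $\mathbf e$ of $N$ on the set $\{q:\dist_v(q_j,p_j)<r_v\text{ for all }j\}$ such that
\[
\bigl|\log\|\mathbf e(q)\|_v-\log\|\mathbf e(p)\|_v\bigr|\leq\eta_vTb_1^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:cube2}, $\Nb$ is a combination of the bundles $\Lb_j$ and $(\pr_j+\pr_k)^*\Lb$ with coefficients $O(Tb_1^2)$. So it suffices to treat $\Lb$ on $A$. Take for $\mathbf e$ a coordinate of maximal absolute value at $p$. For all but finitely many $v$, its norm is $1$ on the residue class of $p$. At the other places, $\log\|\mathbf e\|_v$ is continuous near $p$, uniformly in $p$. Indeed, this holds for each metric in Tate's limit process, and these metrics converge uniformly.
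\end{proof}

\begin{lemma}\label{lem:schwarz}
Let $Z\subseteq A$ be a subvariety with ideal sheaf $\mathcal I$, and let $\Nb$ have size $T$. Suppose that a section $s$ of $N$ on $A^m$ lies in $\pr_j^{-1}(\mathcal I)^{t_j}N$ for each $j$, where $0\leq t_j\leq Tb_1^2$. Then, for all $q\in A^m(\CC_v)$,
\[
\|s(q)\|_v\leq e^{\gamma_vTb_1^2}\,\|s\|_v\prod_j\dist_v(q_j,Z)^{t_j}.
\]
\end{lemma}

\begin{proof}
Take $r_v$ from Lemma \ref{lem:frame} with $\eta=1$. Rescale and translate a system of local parameters at the origin. For each $z\in A(\CC_v)$, this gives an analytic map from the open unit polydisc into the ball of radius $r_v$ about $z$, sending $0$ to $z$. Every $z'$ with $\dist_v(z',z)<e^{-\gamma_v}$ has a preimage of norm at most $e^{\gamma_v}\dist_v(z',z)$.

The factors with $\dist_v(q_j,Z)\geq e^{-\gamma_v}$ can be absorbed in the constant, and we keep those $q_j$ fixed. For the other $j$, use the above map at a point $z_j\in Z$ that almost realizes $\dist_v(q_j,Z)$. Then $s/\mathbf e$ becomes a bounded analytic function that vanishes to order $t_j$ in the $j$-th group of variables. Apply the Schwarz lemma to each group in turn.
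\end{proof}

\begin{lemma}\label{lem:chart}
Let $W\subseteq A$ be $t$-controlled of dimension $w$, and let $p\in W$ be $t$-generic. There is a finite linear projection $\pi:W\to\PP^w$, given by forms over $K$ and \'etale at $p$, with the following properties.
\begin{enumerate}
\item[(i)] The canonical metric on $L|_W=\pi^*\OO_{\PP^w}(1)$ and the pullback of the standard metric differ by a factor at most $e^{c_v}$, where $\sum_vc_v=O(t)$.
\item[(ii)] In affine coordinates $\tau$ centered at $\pi(p)$, the local inverse $\sigma$ of $\pi$ converges for $|\tau|_v<R_v$ and satisfies $\dist_v(\sigma(\tau),p)\leq|\tau|_v/R_v$. Here $0<R_v\leq1$ and $-\sum_v\log R_v=O(t+\hh(p))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose linear forms $\ell_0,\dots,\ell_w$ with bounded integer coefficients and no common zero on $W$. On $W$, each coordinate $X_k$ satisfies an equation $P_k(\ell_0,\dots,\ell_w,X_k)=0$, where $P_k$ is an irreducible $t$-controlled form that is monic in its last variable. This gives (i).

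By genericity and (C2), neither $\ell_0$ nor the derivative of $P_k$ in its last variable vanishes at $p$. So $\pi$ is \'etale at $p$. Dehomogenize by $\ell_0$ and center at $p$. Each equation becomes $Q(\tau,\xi)=0$ with $Q(0,0)=0$ and $a=\partial_\xi Q(0,0)\neq0$. Put $\alpha_v=|a|_v/|Q|_v$, so that
\[
-\sum_v\log\alpha_v=h(Q)=O(t+\hh(p)).
\]
Rescale $\tau$ by a scalar of size $\alpha_v^2$ and $\xi$ by one of size $\alpha_v$, and divide the equation by the coefficient of $\xi$. All coefficients then have absolute value at most $1$. The implicit function theorem gives (ii) with $R_v=e^{-\gamma_v}\min\alpha_v^2$, the minimum being taken over the equations.
\end{proof}

\subsection{A height inequality}\label{sub:inequality}

Fix $m\geq2$. Suppose that $b_j/b_{j+1}\to\infty$ for $j<m$ and that $H\geq b_1^2$. Let $W_j\subseteq A$ be $(H/b_j^2)$-controlled, and let $p_j\in W_j$ be $(H/b_j^2)$-generic. Put
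\[
W=\prod_jW_j,\qquad p=(p_j)_j,\qquad H^*=H+\sum_jb_j^2\,\hh(p_j).
\]

\begin{proposition}\label{prop:inequality}
Let $\Nb$ have size $T$. Let $s\neq0$ be a section of $N|_W$, defined over a field of bounded degree, with $\sum_v\log\|s\|_v\leq O(TH)$. Let $\rho_{j,v}\in(0,1]$ be equal to $1$ for all but finitely many $v$ and satisfy $-\sum_v\log\rho_{j,v}=O(H^*/b_j^2)$. Write $\|s\|_{v,\rho}$ for the supremum of $\|s(q)\|_v$ over the $q\in W(\CC_v)$ with $\dist_v(q_j,p_j)\leq\rho_{j,v}$ for all $j$. Then
\[
h_{\Nb}(p)+\sum_v\log\|s\|_{v,\rho}\geq-o(TH^*).
\]
\end{proposition}

\begin{proof}
Take $\pi_j$ and $R_{j,v}$ from Lemma \ref{lem:chart}, and expand $s$ at $p$ in the resulting coordinates. We first show that its index $\iota$ with respect to $(Tb_j^2)_j$ tends to $0$.

Multiply $s$ by pullbacks of coordinates that do not vanish at $p$, viewed as sections of the $L_{jk}^+$ and the $L_j$. By \eqref{eq:cube1}, we obtain a section $s'$ of $2mTD$, using $O(Tb_1^2)$ factors. Let $k=O(1)$ be the degree of $\pi=\prod_j\pi_j$. The norm of $s'$ along $\pi$ is a non-zero form $G$ of multidegree $(2kmTb_j^2)_j$. Its values are products of $k$ values of $s'$, so $h(G)=O(TH)$ by Lemma \ref{lem:chart}(i). The characteristic polynomial of $s'$ shows that $s'$ divides $\pi^*G$ near $p$. Hence $G$ has index at least $\iota/(2km)$ at $\pi(p)$. If $\iota\gg1$, then Proposition \ref{prop:product} puts some $\pi_j(p_j)$ on a proper $(H/b_j^2)$-controlled subvariety. By (C2), this contradicts the genericity of $p_j$.

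Let $\nu$ be an exponent realizing the index, and let $s_\nu\neq0$ be its coefficient in the fiber of $N$ at $p$. Then $|\nu_j|=o(Tb_j^2)$ and $h_{\Nb}(p)=-\sum_v\log\|s_\nu\|_v$. Fix $\eta>0$ and take $r_v$, $\eta_v$, $\mathbf e$ from Lemma \ref{lem:frame}. Cauchy's inequality for $s/\mathbf e$ on the polydisc with radii $r_vR_{j,v}\rho_{j,v}$ gives
\[
\log\|s_\nu\|_v\leq\log\|s\|_{v,\rho}+\eta_vTb_1^2-\sum_j|\nu_j|\log(r_vR_{j,v}\rho_{j,v}).
\]
After summation over $v$, the last two terms contribute at most $\eta TH^*+o(TH^*)$. Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

When we apply Proposition \ref{prop:inequality} without mentioning the radii, they are all $1$.

\section{Lower height bounds}\label{sec:lower}

\subsection{Points of large height}

The following is a form of the generalized Vojta inequality \cite{Rem,Dil}. It follows quickly from the previous section.

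\begin{proposition}\label{prop:vojta}
In the setting of Subsection \ref{sub:inequality}, suppose that $b_1p_1=\dots=b_mp_m$ and that $(u_j)_j\mapsto(u_j-u_{j+1})_j$ is generically finite on $W$. Then $H^*=O(H)$.
\end{proposition}

\begin{proof}
This is clear if $e=\dim W$ is zero. Otherwise, put $\Nb_0=\sum_{j<m}\Lb_{j,j+1}^-\leq4\Db$. By \eqref{eq:homogeneity} and \eqref{eq:numbers}, there is a fixed integer $R\geq1$ with
\[
(RN_0)^e-e(RN_0)^{e-1}D\geq V.
\]
For $\Nb_1=R\Nb_0+\OO(CH)$, it follows that
\[
\Nb_1^{e+1}-(e+1)\Nb_1^e\Db\geq(e+1)\bigl(CHV-R^e\Nb_0^e\Db\bigr).
\]
By \eqref{eq:numbers}, this is positive for a large fixed $C$. Lemma \ref{lem:yuan} gives some $T\geq1$ and a non-zero section $s$ of $T(R\Nb_0-\Db)$ with $\sum_v\log\|s\|_v\leq CTH$. This bundle has size $RT$, and its height at $p$ is $-T(H^*-H)$. Proposition \ref{prop:inequality} yields $H^*-H\leq CH+o(H^*)$.
\end{proof}

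\subsection{Comparing two measures}

The next proposition extends the lower bound of \cite[Section 5]{BDK} to a varying second factor; compare also \cite{OAI}. We write $\Lb^{(n)}$ for the pullback of $\Lb$ under $(x,y)\mapsto nx-y$.

\begin{proposition}\label{prop:bogomolov}
Let $X\subseteq A$ be fixed and irreducible of dimension $d\geq1$. Let $n\geq1$, let $W\subseteq A$ be $n^2$-controlled, and suppose that $X-W$ has finite stabilizer. Then there are a fixed $\kappa>0$, an integer $T\geq1$, and a non-zero section $s$ of $T\Lb^{(n)}$ on $X\times W$, defined over a field of bounded degree, such that
\[
\sum_v\log\|s\|_v\leq-\kappa Tn^2.
\]
\end{proposition}

\begin{proof}
Put $e_0=d+\dim W$. The geometric degree of $L^{(n)}$ on $X\times W$ is $O(n^{2d})$. By Lemma \ref{lem:yuan} with $\Nb_2=\OO(\kappa n^2)$, it suffices to show that $(\Lb^{(n)})^{e_0+1}\gg n^{2d+2}$. Suppose instead that this number is $o(n^{2d+2})$.

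Let $k=g+1$ and $e=ke_0$. On $(X\times W)^k$, put $z_j=nx_j-y_j$ and
\[
\Nb=\sum_{j\leq k}z_j^*\Lb,\qquad\Nb'=\sum_{j<k}(z_j-z_{j+1})^*\Lb.
\]
We use \eqref{eq:numbers} with weight $n$ on the copies of $X$ and weight $1$ on the copies of $W$, so that $H=n^2$ and $V=n^{2dk}$. We have $\Nb'\leq4\Nb\leq8\Db$. Lemma \ref{lem:finite} and \eqref{eq:homogeneity} give $N^e\geq V$ and $N'^e\geq V$. Our assumption gives
\begin{equation}\label{eq:small}
\Nb^e\Nb'\leq4\Nb^{e+1}=o(n^2V).
\end{equation}

Push $c_1(\Nb)^e$ and $c_1(\Nb')^e$ forward to $X^k(\CC)$, and normalize them to probability measures $\mu$ and $\mu'$. Both forms are translation invariant. So $\mu$ and $\mu'$ are given by invariant forms on $A^k(\CC)$, obtained by integration over $W^k$. The factor $V$ cancels in the normalization, and these forms depend only on the homology class of $W$. This class ranges over a finite set, so $\mu$ and $\mu'$ are fixed.

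The measure $\mu$ is the $k$-th power of a measure on $X(\CC)$. Hence its density is non-zero at $(x,\dots,x)$ for some smooth point $x$. The form defining $\mu'$ is annihilated by every diagonal vector $(\xi,\dots,\xi)$, because $c_1(\Nb')$ is. Taking $0\neq\xi\in T_xX$, we see that the density of $\mu'$ vanishes at $(x,\dots,x)$. Thus $\mu\neq\mu'$, and there is a fixed smooth function $\phi$ on $A^k(\CC)$ with
\[
\int\phi\,d\mu<0<\int\phi\,d\mu'.
\]

Work over a field of definition of $W$ that contains $K$ and has bounded degree. Its place defined by $\Qbar\subseteq\CC$ has weight $\varpi\gg1$. Let $\Phi$ be the trivial bundle with $\|1\|=e^{-\phi}$ at this place and trivial metrics elsewhere. Put $\Mb=C\sum_jx_j^*\Lb+\OO(C)$. For a large fixed integer $C$, both $\Mb+\Phi$ and $\Mb-\Phi$ are nef. Set
\[
\Nb_1=R\Nb'+n^2(\Mb+\Phi),\qquad\Nb_2=n^2\Mb.
\]
Expanding in the positive integer $R$ and using \eqref{eq:numbers}, we obtain
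\[
\Nb_1^{e+1}-(e+1)\Nb_1^e\Nb_2\geq(e+1)R^en^2\varpi N'^e\int\phi\,d\mu'-O(R^{e-1}n^2V),
\]
with an implied constant independent of $R$. This is positive for a large fixed $R$. So a multiple of $R\Nb'+n^2\Phi$ has a small section. Intersecting with $\Nb^e$ gives
\[
0\leq R\,\Nb^e\Nb'+n^2\varpi N^e\int\phi\,d\mu,
\]
which contradicts \eqref{eq:small}.
\end{proof}

\section{The transverse case}\label{sec:transverse}

In this section, $A\neq0$ and $X\subseteq A$ is a fixed irreducible subvariety that is \emph{transverse}, that is, contained in no translate of a proper abelian subvariety. In particular, $d=\dim X\geq1$. We let $x\in X$ be generic, let $n\to+\infty$, and put
\[
y=nx,\qquad S=n^2(1+\hh(x)).
\]
We use Subsection \ref{sub:inequality} with $(b_1,b_2)=(n,1)$, $H=n^2$, $W_1=X$, and $p=(x,y)$. Then $S\leq H^*\leq2S$.

\subsection{Controlled varieties through $nx$}

\begin{proposition}\label{prop:fill}
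If $W$ is $n^2$-controlled and contains $y$, then $X-W=A$.
\end{proposition}

\begin{proof}
Take a counterexample with $\dim A+\dim W$ minimal. Then $y$ is $n^2$-generic in $W$. The identity component $B$ of the stabilizer of $X-W$ is fixed by (C3). By (C1), the images in $A/B$ form another counterexample, so $B=0$. Lemma \ref{lem:finite}(ii) and Proposition \ref{prop:vojta} now give $H^*=O(n^2)$.

Apply Proposition \ref{prop:inequality} to the section from Proposition \ref{prop:bogomolov}. The height of $T\Lb^{(n)}$ at $p$ is zero, so $-\kappa Tn^2\geq-o(Tn^2)$. This is a contradiction.
\end{proof}

\subsection{The greatest common divisor}

We allow $Z$ to move, as this is needed in Section \ref{sec:proof}.

\begin{proposition}\label{prop:gcd}
Let $Z\subseteq A$ be a non-empty closed subset, defined over $K$, with $O(1)$ components, all of which are $n^2$-controlled. Suppose that $\codim Z\geq d+1$. Then $y\notin Z$, and the following holds.
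\begin{enumerate}
\item[(i)] If $\codim Z\geq d+2$ or $\hh(x)\to\infty$, then $h_Z^\circ(y)=o(S)$.
\item[(ii)] Let $\mu_v\geq0$ be indexed by the places of $K$ and vanish for all but finitely many of them. Suppose that $\sum_v\mu_v=O(n^2)$ and that $e^{-\mu_v}\in|K^\times|_v$ for finite $v$. Then
\[
\sum_v\min\{\mu_v,-\log\dist_v(y,Z)\}=o(S).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Proposition \ref{prop:fill} shows that $y\notin Z$. Let $W$ be an $n^2$-controlled variety of minimal dimension through $y$. Then $y$ is $n^2$-generic in $W$, and $X-W=A$.

Fix $\delta>0$ with $\delta(\deg W)^g\deg X<1$, and then a large integer $M$. Put $a=\lfloor\delta n^2\rfloor$. Below, $C$ denotes constants that are independent of $\delta$ and $M$, while the $o$-terms may depend on both.

\smallskip
\emph{The space of auxiliary functions.} Let $(f_k)$ be a maximal family of monomials of degree $a$ that are linearly independent on $X$. Let $(\theta_l)$ be a fixed $K$-basis of $H^0(A,ML)$. Consider the sections
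\[
F(x',y')=\sum_{k,l}c_{kl}\,f_k(x')\,\theta_l(nx'-y')
\]
of $\Nb=a\Lb_1+M\Lb^{(n)}$ on $X\times A$. This bundle has size $M$. We identify $F$ with its coefficient vector in $K^r$, where $r\geq C^{-1}(\delta n^2)^dM^g$. By Lemma \ref{lem:zero}, no $F\neq0$ vanishes on $X\times W$.

Let $U\subseteq K^r$ consist of the $F$ that vanish on $X\times Z$, and put $r'=r-\dim U$. For a component $Z'$ of $Z$, multiplication by a suitable section of $ML_{12}^+$ embeds $H^0(X\times Z',N)$ in
\[
H^0(X,(2Mn^2+a)L)\otimes H^0(Z',2ML).
\]
Every irreducible $Y\subseteq A$ satisfies $h^0(Y,kL)\leq k^{\dim Y}\deg Y+\dim Y$. Hence
\begin{equation}\label{eq:dirichlet}
r'/r\leq C\delta^{-d}M^{d-\codim Z}.
\end{equation}
We take $M$ so large that this is at most $1/2$.

There are numbers $B_v\geq1$ with $\sum_v\log B_v\leq C\delta n^2+o(n^2)$ such that, on $(X\times A)(\CC_v)$,
\begin{equation}\label{eq:lipschitz}
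\begin{aligned}
\|F(x',y')\|_v&\leq B_v|F|_v&&\text{for }F\in\CC_v^r,\\
\|F(x',y')\|_v&\leq B_v|F|_v\dist_v(y',Z)&&\text{for }F\in U\otimes\CC_v.
\end{aligned}
\end{equation}
Indeed, the $f_k$ contribute at most $C\delta n^2$, the $\theta_l$ contribute $O(1)$, and the number of terms contributes $\log r$. For the second line, note that $F(x',\cdot)$ is a linear form in the $\theta_l(nx'-\cdot)$ that vanishes on $Z$. The map defined by these sections is Lipschitz with a constant independent of $n$ and $x'$.

\smallskip
\emph{The choice of $F$ in case (i).} By (C1), the points $(x',z)\in X\times Z$ with $\hh(x')\leq C$ and $\hh(z)\leq Cn^2$ are Zariski dense. Evaluation at such a point is a linear form in the $c_{kl}$ of height at most $CMn^2$, and these forms cut out $U\otimes\Qbar$. Take $0\neq F\in U$ from Lemma \ref{lem:siegel}. Put $Q_v=|F|_v$ and $\mu_v=\infty$. By \eqref{eq:dirichlet},
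\begin{equation}\label{eq:Qone}
\sum_v\log Q_v\leq C\delta^{-d}M^{d+1-\codim Z}n^2+o(n^2).
\end{equation}

\smallskip
\emph{The choice of $F$ in case (ii).} Let $Q\geq1$. Put $Q_v=Q$ for archimedean $v$ and $Q_v=1$ otherwise. Let $\Lambda_v$ be the image of $\{F\in K_v^r:|F|_v\leq Q_v\}$ in $K_v^r/(U\otimes K_v)$. Split $\Lambda_v$ into sets whose differences lie in $e^{-\mu_v}\Lambda_v$; at a finite place, this means scaling by an element of absolute value $e^{-\mu_v}$. At a finite place, $e^{[K_v:\QQ_v]r'\mu_v}$ sets suffice. At a complex place, $(5e^{\mu_v})^{2r'}$ sets suffice. The product of these numbers is at most $e^{Cr'n^2}$.

Choose $Q$ with $Q^r=e^{Cr'n^2}$. Two integer vectors with entries in $[0,Q]$ then lie in the same set at every place. Their difference $F\neq0$ satisfies $|F|_v\leq Q_v$. It is congruent modulo $U\otimes K_v$ to a vector of norm at most $e^{-\mu_v}Q_v$. By \eqref{eq:dirichlet},
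\begin{equation}\label{eq:Qtwo}
\sum_v\log Q_v\leq C\delta^{-d}M^{-1}n^2.
\end{equation}

\smallskip
\emph{Conclusion.} In both cases, put
\[
\rho_{1,v}=1,\qquad\rho_{2,v}=\max\{e^{-\mu_v},\dist_v(y,Z)\}.
\]
The quantity to be bounded is $\Sigma=-\sum_v\log\rho_{2,v}$, and $\Sigma=O(S)$ by \eqref{eq:liouville}. From \eqref{eq:lipschitz}, we get $\sum_v\log\|F\|_v\leq O(n^2)$ and
\[
\|F\|_{v,\rho}\leq e^{\gamma_v}B_vQ_v\,\rho_{2,v}.
\]
Moreover, $h_{\Nb}(p)=a\,\hh(x)$. Proposition \ref{prop:inequality}, applied to $F|_{X\times W}$, therefore gives
\[
\Sigma\leq C\delta S+\sum_v\log Q_v+o(S).
\]
Divide by $S$ and take the limit along the ultrafilter. If $\hh(x)\to\infty$, the sum contributes nothing, since $n^2=o(S)$. In the remaining cases, it contributes at most $C\delta^{-d}/M$, by \eqref{eq:Qone} or \eqref{eq:Qtwo}. Letting $M\to\infty$ and then $\delta\to0$ shows that $\Sigma=o(S)$.
\end{proof}

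\section{The case of a point}\label{sec:point}

In this section, $P\in A(K)$ is a fixed point that lies in no proper algebraic subgroup, and $n\to+\infty$. For abelian surfaces, Proposition \ref{prop:point} below is due to Levin \cite{Lev}.

\subsection{Setup}

Given $m\geq2$, we pass to $m$ independent copies of our family. The new indices are tuples $(i_1,\dots,i_m)$. A statement holds for almost all tuples if it holds for almost all $i_1$, for almost all $i_2$ given $i_1$, and so on. This defines an ultrafilter. A subscript $j$ denotes evaluation at $i_j$. Then $n_{j+1}/n_j\to\infty$. We put
\[
\Pi=n_1\cdots n_m,\qquad b_j=\Pi/n_j,\qquad p_j=n_jP.
\]
Thus $b_j/b_{j+1}\to\infty$ and $b_jp_j=\Pi P$ for all $j$.

Suppose that $nP\in W$ is $t$-generic for every $t=o(n^2)$. Then $p_j\in W_j$ is $t$-generic for every $t=o(n_j^2)$, although $t$ may now depend on the whole tuple. To see this, fix a bound for the degree and for the degree of the field of definition. The least height of a proper subvariety of $W_j$ through $p_j$ obeying this bound depends only on $i_j$. So its ratio to $n_j^2$ has the same limit as in the original family.

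\begin{lemma}\label{lem:ML}
The point $nP$ is $t$-generic in $A$ for every $t=o(n^2)$.
\end{lemma}

\begin{proof}
Suppose that $nP$ lies on a $t$-controlled $W\subsetneq A$ with $t=o(n^2)$, and take $\dim A+\dim W$ minimal. Then $nP$ is $t'$-generic in $W$ for every $t'=o(n^2)$. As in the proof of Proposition \ref{prop:fill}, the stabilizer of $W$ is finite.

Pass to $m=g+1$ copies and put $H=\sum_jb_j^2t_j=o(\Pi^2)$. Then $t_j\leq H/b_j^2=o(n_j^2)$, so we are in the setting of Subsection \ref{sub:inequality}. Lemma \ref{lem:finite}(i) and Proposition \ref{prop:vojta} give $\Pi^2\hh(P)=O(H)$. This is impossible, since $P$ is not torsion.
\end{proof}

\subsection{The greatest common divisor}

\begin{proposition}\label{prop:point}
If $Z\subseteq A$ is a fixed closed subscheme of codimension $\geq2$, then $h_Z(nP)=o(n^2)$.
\end{proposition}

\begin{proof}
We may assume that $Z$ is reduced and irreducible. By Lemma \ref{lem:ML}, $nP\notin Z$. By Lemma \ref{lem:distance}, it suffices to bound $h_Z^\circ(nP)$. Choose sections $f,f'$ of some $kL$ that vanish on $Z$ and whose divisors have no common component.

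Fix an integer $R\geq1$. Choose $m$ so large that $\tau=2Rk/(m+1)$ satisfies $\tau<1/2$ and $mg^2\tau^2\leq1/2$. Pass to $m$ copies, and put $W_j=A$ and $H=b_1^2$. By Lemma \ref{lem:ML}, we are in the setting of Subsection \ref{sub:inequality}, and $H^*=(m\hh(P)+o(1))\Pi^2$. Let
\[
\Nb=\Db+\sum_{j<l}\Lb_{jl}^-,\qquad\text{so that}\quad h_{\Nb}(p)=m\Pi^2\hh(P).
\]

In the variables $b_j\pr_j$, the bundle $N$ corresponds to the quadratic form with matrix $(m+1)I-J$, where all entries of $J$ are $1$. Its inverse $(I+J)/(m+1)$ has diagonal entries $2/(m+1)$. So for $\nu=1,2$, the form corresponding to
\[
N_{j,\nu}=N-\nu Rkb_j^2L_j
\]
is positive definite, and its determinant is $1-\nu\tau$ times the original one. Let $T$ be large and sufficiently divisible, and put $r=h^0(A^m,TN)$. By Riemann--Roch, $h^0(A^m,TN_{j,\nu})=(1-\nu\tau)^gr$.

Put $t_j=RTb_j^2$ and
\[
U_j=(\pr_j^*f)^{t_j}H^0(A^m,TN_{j,1})+(\pr_j^*f')^{t_j}H^0(A^m,TN_{j,1})\subseteq H^0(A^m,TN).
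\]
The two summands intersect in a copy of $H^0(A^m,TN_{j,2})$. So the codimension of $U_j$ is
\[
\bigl(1-2(1-\tau)^g+(1-2\tau)^g\bigr)r\leq g^2\tau^2r,
\]
and $\bigcap_jU_j$ has dimension at least $r/2$.

By positive definiteness, a fixed multiple of $\Nb_{j,1}$ is the sum of $\Db$ and $O(1)$ pullbacks of $\Lb$ under homomorphisms. The corresponding products of coordinates embed $A^m$. Since $T$ is large, monomials in these products span $H^0(A^m,TN_{j,1})$. Hence each $U_j$ has a $K$-basis of sections with norms at most $e^{\gamma_vTb_1^2}$.

Take one linear combination of each of these $m$ bases, and require them all to be equal. There are at most $mr$ unknowns, and the solution space has dimension at least $r/2$. Equality can be tested at torsion points, which gives linear equations of height $O(Tb_1^2)$. By Lemma \ref{lem:siegel}, there is a section $0\neq s\in\bigcap_jU_j$ with $\sum_v\log\|s\|_v\leq O(Tb_1^2)$.

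Regard $T\Nb$ as a bundle of size $RT$, and put $\rho_{j,v}=\dist_v(p_j,Z)$. These radii are allowed in Proposition \ref{prop:inequality} by \eqref{eq:liouville}. Lemma \ref{lem:schwarz} gives
\[
\sum_v\log\|s\|_{v,\rho}\leq O(Tb_1^2)-RT\sum_jb_j^2\,h_Z^\circ(p_j).
\]
We have $b_1^2=o(\Pi^2)$. So Proposition \ref{prop:inequality}, divided by $T\Pi^2$, yields
\[
R\sum_j\frac{h_Z^\circ(n_jP)}{n_j^2}\leq m\hh(P)+o(1).
\]
Thus $\lim h_Z^\circ(nP)/n^2\leq\hh(P)/R$. Since $R$ is arbitrary, the limit is zero.
\end{proof}

\section{Proof of Theorem \ref{thm:sequence}}\label{sec:proof}

We may assume that $Z$ is reduced and irreducible. Let $B$ be the abelian subvariety generated by $X-X$, and put $A'=A/B$. Choose an isogeny $\varphi:A\to B\times A'$ whose second component is the quotient map. We have $h_Z\leq h_{\varphi(Z)}\circ\varphi+O(1)$, and $\varphi$ changes canonical heights by a bounded factor. So we may assume that
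\[
A=B\times A',\qquad X=X'\times\{P\},
\]
where $X'$ is transverse in $B$ and $P\in A'(K)$ lies in no proper algebraic subgroup. If $B=0$, the theorem follows from Lemma \ref{lem:ML} and Proposition \ref{prop:point}. So let $B\neq0$.

Write $nx=(y,t)$ with $t=nP$. Put $d=\dim X$ and $S=n^2(1+\hh(x))$. Let $\overline Z$ be the image of $Z$ in $A'$. By Lemma \ref{lem:ML}, $t$ is generic in $A'$. We distinguish three cases.

\emph{Suppose that $\codim\overline Z\geq2$.} Then $t\notin\overline Z$, so $nx\notin Z$. By Proposition \ref{prop:point},
\[
h_Z(nx)\leq h_{\overline Z}(t)+O(1)=o(n^2).
\]

\emph{Suppose that $\overline Z=A'$.} The fiber $Z_t$ is defined over $K$, and its codimension in $B$ is $\codim Z\geq d+1$. By (C2), it has $O(1)$ components, and they are $n^2$-controlled. Proposition \ref{prop:gcd} gives $y\notin Z_t$, so $nx\notin Z$. With $Y$ as in Lemma \ref{lem:distance}, we have
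\[
h_Z(nx)\leq C\bigl(h^\circ_{Z_t}(y)+h_Y(t)\bigr)+O(1).
\]
If $\codim Z\geq d+2$ or $\hh(x)\to\infty$, this is $o(S)$ by Propositions \ref{prop:gcd}(i) and \ref{prop:point}.

\emph{Suppose that $\codim\overline Z=1$.} Again $nx\notin Z$. We have $h_Z(nx)\leq h_{\overline Z}(t)+O(1)=O(n^2)$, which is $o(S)$ if $\hh(x)\to\infty$. It remains to treat the case $\codim Z\geq d+2$.

Choose an irreducible $Z'\supseteq Z$ of dimension $\dim Z+1$ that is not contained in $B\times\overline Z$. Its image strictly contains $\overline Z$, so it maps onto $A'$. Moreover, $\codim Z'\geq d+1$. Put $\mu_v=\lambda_{\overline Z,v}(t)$. Since $t\in A'(K)$, these numbers satisfy the hypotheses of Proposition \ref{prop:gcd}(ii). We have $Z\subseteq Z'\cap(B\times\overline Z)$. Hence Lemma \ref{lem:distance}, applied to $Z'$, gives
\[
\lambda_{Z,v}(nx)\leq C\min\{\mu_v,-\log\dist_v(y,Z'_t)\}+C\lambda_{Y,v}(t)+\gamma_v
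\]
for a fixed $Y\subseteq A'$ of codimension $\geq2$. Sum over $v$. The first term contributes $o(S)$ by Proposition \ref{prop:gcd}(ii), applied to $Z'_t$. The second contributes $o(n^2)$ by Proposition \ref{prop:point}. This proves Theorem \ref{thm:sequence}, and with it Theorem \ref{thm:main}.\qed

\end{document}
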